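# A proof of Geelen's Growth Rate Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau_a(M)$ be the least number of sets of rank at most $a$ that cover a matroid $M$. Geelen conjectured in 2008 that, in a minor-closed class omitting some uniform matroid of rank $a+1$, the maximum of $\tau_a$ grows linearly, quadratically or exponentially with the rank. The case $a=1$ is the Growth Rate Theorem. For general $a$, work of Geelen and Nelson settled the exponential case and showed that the growth is otherwise bounded by some polynomial. We prove the linear and quadratic cases, and with them the full conjecture.

## 1. Introduction

All matroids are finite, and bounds on $\tau_a$ refer to matroids of positive rank. For $1\le a<b$, let $\mathcal U(a,b)$ be the class of matroids with no $U_{a+1,b}$-minor. We write $B(G)$ for the bicircular matroid of a graph $G$. We prove the following conjecture of Geelen [2], in the form stated in [6, Conjecture 1.2].

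**Theorem 1.1.** *Let $a\ge1$ and let $\mathcal M$ be a minor-closed class of matroids. There is a constant $c$ such that one of the following holds.*

1. *$\tau_a(M)\le c\,r(M)$ for all $M\in\mathcal M$.*
2. *$\tau_a(M)\le c\,r(M)^2$ for all $M\in\mathcal M$, and $\mathcal M$ contains all graphic matroids or all bicircular matroids.*
3. *There is a prime power $q$ such that $\tau_a(M)\le c\,q^{r(M)}$ for all $M\in\mathcal M$, and $\mathcal M$ contains all $\mathrm{GF}(q)$-representable matroids.*
4. *$\mathcal M$ contains all uniform matroids of rank $a+1$.*

Each bound is best possible up to the constant factor.

### Previous results

For $a=1$, Theorem 1.1 is due to Geelen, Kabell, Kung and Whittle [3, 5, 10]; see [9, 13] for refinements. For general $a$, Geelen and Nelson [6] proved a dichotomy between polynomial and exponential growth, which Nelson sharpened as follows.

**Theorem A** ([12, Theorem 1.1]). *In the setting of Theorem 1.1, either outcome 3 or 4 holds, or there is a constant $c$ such that $\tau_a(M)\le r(M)^c$ for all $M\in\mathcal M$ of rank at least $2$.*

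The exponent here depends on the class. To my knowledge this has remained the best general bound (see [1] for a recent use), and neither the linear nor the quadratic case was known for any $a\ge2$.

### New results

**Theorem 1.2.** *For all $1\le a<b$ and $t$ there is a constant $c$ such that every $M\in\mathcal U(a,b)$ with no $M(K_t)$-minor and no $B(K_t)$-minor satisfies $\tau_a(M)\le c\,r(M)$.*

**Theorem 1.3.** *For all $1\le a<b$ and $n\ge 2$ there is a constant $c$ such that every $M\in\mathcal U(a,b)$ with no rank-$n$ projective geometry minor satisfies $\tau_a(M)\le c\,r(M)^2$.*

For example, every real- or complex-representable matroid in $\mathcal U(a,b)$ is covered by $O(r^2)$ flats of rank at most $a$.

### Results that we use

A matroid is *round* if it is not the union of two proper flats, or equivalently if it has no two disjoint cocircuits. A *frame matroid* is a restriction of a matroid that has a basis $V$ such that every element is spanned by at most two elements of $V$. Frame matroids form a minor-closed class [14]. A *clique* is a matroid consisting of a basis $B$ and, for each pair $\{i,j\}\subseteq B$, an element $e_{ij}$ such that $\{i,j,e_{ij}\}$ is a triangle.

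Two matroids on the same ground set are *adjacent* if they arise from a common single-element extension, one by deleting and the other by contracting the new element. The *distance* between two matroids is the length of a shortest chain of adjacent matroids joining them.

**Theorem B** (Geelen and Kabell [4, Theorem 1.1]). *For all $a,b,t$ there is an $n$ such that every round matroid in $\mathcal U(a,b)$ of rank greater than $n$ has an $M(K_t)$-minor or a $B(K_t)$-minor.*

**Theorem C** (Geelen and Nelson [8, Theorem 1.2]). *For all $a,b,n$ there is a $k_0$ with the following property. If $M\in\mathcal U(a,b)$ has a spanning clique restriction and no rank-$n$ projective geometry minor, then $M$ is within distance $k_0$ of a frame matroid.*

The originals exclude a matroid $U_{s,2s}$. They imply these versions because $U_{a+1,b}$ is a minor of $U_{b,2b}$. We also use Ramsey's theorem and the matroid intersection theorem.

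### Method

For Theorem 1.2 we explore the matroid by a randomised breadth-first search. Each layer is built from boundedly many pieces whose round minors are smaller than those of $M$, and an extension lemma reassembles these pieces. For Theorem 1.3 we show that a minimal counterexample becomes locally a frame matroid after a bounded contraction. A count of paths of length two then gives a contradiction.

Several ideas come from earlier work. Thick sets and weights exponential in the rank are from [6], and the route through round minors is from [10]. Growing a contracted set and inducting on its neighbourhood goes back to Mader [11]. Lemma 5.1 is modelled on rooted clique arguments in [15, 7], and Lemma 5.2 uses the stacks of [12, 8]. Reducing a quadratic bound to the highly connected case follows [7, 9].

## 2. Blocks and stars

Notation follows Oxley [14], with one change: **we keep contracted elements as loops.** Thus the *contraction* $M/C$ has the same ground set $E$ as $M$, and $M/C=M/\operatorname{cl}(C)$. The extra loops affect none of our hypotheses or conclusions. Every minor is a spanning restriction of a contraction.

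We write $X+u$ for $X\cup\{u\}$. The function $\sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y)$ is monotone in both arguments. If it is zero, then $X$ and $Y$ are *skew*, and $(M/Y)|X=M|X$. Sets are *mutually skew* if the rank of their union is the sum of their ranks.

Fix an integer $d\ge3$. A set $X$ is *thick* if, whenever it lies in a union of $d$ flats, it lies in one of them. It is *round* if this holds for unions of two flats. Thick sets are round. The following facts are immediate.

- Each property depends only on $M|X$, is unaffected by loops, and holds if $r(X)\le1$.
- Each property is preserved by contraction and by taking closures.
- If $X$ is round and is not contained in a flat $F$, then $X-F$ spans $X$. In particular, every cocircuit that meets $X$ spans $X$.

A *block* is a maximal thick set of positive rank. Blocks are flats, and they cover $E$ if $r(M)>0$. Let $\beta(M)$ be the number of blocks.

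Let $\mathcal R_n$ be the class of matroids with no round minor of rank greater than $n$. In such matroids, thick sets have rank at most $n$.

**Lemma 2.1.**

(i) *A flat of rank $k$ contains at most $d^k$ blocks.*

(ii) *If $M\in\mathcal U(a,b)$ and $d\ge\binom{b-1}{a}$, then thick sets have rank at most $a$. Hence $\tau_a(M)\le\beta(M)$.*

*Proof.* (i) A thick flat contains at most one block. Any other flat is a union of $d$ flats of smaller rank, and each block in it lies in one of these. Apply induction.

(ii) A thick set of larger rank would contract to a thick matroid of rank $a+1$. In that matroid, a maximal uniform restriction of rank $a+1$ has at most $b-1$ elements. The closures of its $a$-subsets cover the ground set, contradicting thickness. ∎

For a nonloop $u$ and sets $X,Y$, we will often use the condition
$$X\subseteq\operatorname{cl}(Y+u)\qquad\text{and}\qquad u\in\operatorname{cl}(X\cup Y).\tag{1}$$
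By exchange, the first part implies the second if $X\not\subseteq\operatorname{cl}(Y)$. A block $X$ is a *neighbour* of $u$ if (1) holds for some block $Y$, possibly $Y=X$.

When working in a minor-closed class whose thick sets have rank at most $h$, we put
$$D=d^{h+1}+1,\qquad \mu(M)=\sum_{X\text{ a block of }M}D^{r(X)}.$$
Thus $\beta(M)\le\mu(M)\le D^h\beta(M)$.

**Lemma 2.2.**

(i) *For $S\subseteq E$, the difference $\mu(M)-\mu(M|S)$ is at least the number of blocks of $M$ that are not the closure of a thick subset of $S$.*

(ii) *A nonloop $u$ has at least $D^{-h}(\mu(M)-\mu(M/u))$ neighbours.*

*Proof.* Call $D^{r(X)}$ the weight of a block $X$.

(i) Assign each block of $M|S$ to a block $G$ of $M$ containing it. If an assigned block spans $G$, then it equals $G\cap S$. It is then the only block assigned to $G$, and it has the same weight. Otherwise the blocks assigned to $G$ have total weight at most $d^hD^{r(G)-1}<D^{r(G)}$.

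(ii) A block that is not a neighbour of $u$ does not contain $u$, so it has the same rank in $M/u$. Assign it to a block $G$ of $M/u$ containing it. If an assigned block $Y$ spans $G$ in $M/u$, then no other block $X$ is assigned to $G$, since $X$ and $Y$ would satisfy (1). Otherwise at most $d^{h+1}$ blocks are assigned to $G$, all of rank less than $r_{M/u}(G)$. In both cases their total weight is at most the weight of $G$. So the non-neighbours have total weight at most $\mu(M/u)$. ∎

The *star* of a nonloop $u$ is the flat
$$\operatorname{St}_M(u)=\bigcap\{\operatorname{cl}(C^*): C^*\text{ is a cocircuit containing }u\}.$$
Cocircuits of $M/C$ are cocircuits of $M$. Hence $\operatorname{St}_M(u)\subseteq\operatorname{St}_{M/C}(u)$ whenever $u\notin\operatorname{cl}(C)$.

**Lemma 2.3.**

(i) *If $X$ and $Y$ are round and satisfy (1), then $X\subseteq\operatorname{St}_M(u)$.*

(ii) *If $M\in\mathcal R_n$, there is no independent set $\{p_0,\dots,p_n\}$ of size $n+1$ with $p_j\in\operatorname{St}_M(p_i)$ for all $i<j$.*

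(iii) *If $M\in\mathcal R_n$, then every contraction of $M/u$ that is spanned by $\operatorname{St}_M(u)$ lies in $\mathcal R_{n-1}$.*

*Proof.* (i) A cocircuit containing $u$ meets $X$ or $Y$, so it spans $X$ or $Y+u$. In either case it spans $X$.

(ii) Given such a set, contract so that it becomes a basis. The resulting matroid is not round, so it has disjoint cocircuits $C_1^*\ni p_i$ and $C_2^*\ni p_j$, with $i<j$, say. Then $p_j\in\operatorname{cl}(C_1^*)\subseteq E-C_2^*$, a contradiction.

(iii) Otherwise, after contracting further, some such contraction $M/(C+u)$ is round and has rank at least $n$. We may take $C$ independent in $M/u$. In $M/C$, every cocircuit containing $u$ is spanning, so it meets every cocircuit. Two cocircuits avoiding $u$ are cocircuits of $M/(C+u)$, so they meet too. Thus $M/C$ is round and has rank greater than $n$, a contradiction. ∎

## 3. An extension lemma

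A matroid is *$c$-sparse* if each of its minors $N$ satisfies $\beta(N)\le c\,r(N)$. A set $S$ is *$c$-thin* in $M$ if every contraction of $M$ spanned by $S$ is $c$-sparse. Thinness is preserved by taking subsets, closures and contractions. If $S$ is $c$-thin, then $M|S$ is $c$-sparse.

**Lemma 3.1.** *For all $d,n,c$ there is a $c'$ with the following property. If $M\in\mathcal R_n$, the set $S$ is $c$-thin in $M$, and $M/S$ is $c$-sparse, then $M$ is $c'$-sparse.*

*Proof.* Use $\mu$ with $h=n$. The hypotheses pass to contractions. By Lemma 2.2(i), restriction increases $\beta$ by a factor of at most $D^n$. So it suffices to bound $\beta(M)$ by a constant times $r(M)$.

We may assume that $S$ is a flat. It contains at most $c\,r(S)$ blocks. Let $\mathcal B$ be the family of the other blocks.

*Step 1: we arrange a constant fraction of $\mathcal B$ along a chain of flats.*

Put $A_0=S$. For $j\ge1$, let $\mathcal P_j$ be a largest family of blocks, none contained in $A_{j-1}$, whose union has rank at most $n$ in $M/S$. Put
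$$A_j=\operatorname{cl}\Big(A_{j-1}\cup\bigcup\mathcal P_j\Big),\qquad w_j=|\mathcal P_j|.$$
Then $w_1\ge w_2\ge\cdots$ and $r_{M/S}(A_j)\le nj$. Eventually $A_j=E$ and $w_j=0$.

Each block contained in $A_{2j}$ but not in $A_j$ lies in a block of $(M/S)|A_{2j}$. That matroid has at most $2cnj$ blocks, each of rank at most $n$. So the number of blocks contained in $A_{2j}$ but not in $A_j$ is at most
$$2cnj\,w_{j+1}\le4cn\sum_{j/2<i\le j}w_i.$$
Similarly, at most $cn\,w_1$ members of $\mathcal B$ lie in $A_1$. Summing over $j=1,2,4,\dots$ gives $|\mathcal B|\le5cn\sum_jw_j$.

Refine the chain $(A_j)$ to a chain of flats $S=F_0\subset F_1\subset\dots\subset F_m=E$ whose ranks increase by one at each step. Let $\mathcal Q_i$ consist of the members of $\bigcup_j\mathcal P_j$ that are contained in $F_i$ but not in $F_{i-1}$. Each $\mathcal Q_i$ is a subfamily of a single $\mathcal P_j$. Hence
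$$r_{M/S}\Big(\bigcup\mathcal Q_i\Big)\le n\qquad\text{and}\qquad|\mathcal B|\le5cn\sum_i|\mathcal Q_i|.\tag{2}$$

*Step 2: we contract these families into the span of $S$.*

We choose $e_i\in F_i-F_{i-1}$ for $i=1,\dots,m$ in turn, and put $N_i=(M/\{e_1,\dots,e_i\})|F_i$, with $N_0=M|S$. Let $\ell=d^{2n+1}$. We claim that $e_i$ can be chosen so that
$$|\mathcal Q_i|\le n\ell\,\big(\mu(N_i)-\mu(N_{i-1})\big)+\ell.\tag{3}$$

Let $I=\{e_1,\dots,e_{i-1}\}$, $L=(M/I)|F_i$ and $H=F_{i-1}$. Then $H$ is a hyperplane of $L$, and $(L/e)|H=L|H=N_{i-1}$ for each $e\in F_i-H$. Choose $e_i$ among these elements to maximise $\mu(L/e_i)$, and put $\delta=\mu(N_i)-\mu(N_{i-1})\ge0$.

Since $I$ is skew to $S$, (2) gives $\sqcap_M(S\cup\bigcup\mathcal Q_i,\,I)\le n$. So contracting $I$ lowers the rank of any subset of $\bigcup\mathcal Q_i$ by at most $n$. By Lemma 2.1(i), a set of rank at most $n+1$ in $L$ therefore contains at most $\ell$ members of $\mathcal Q_i$.

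Let $e\in F_i-H$, and suppose that $X\in\mathcal Q_i$ is not contained in $\operatorname{St}_L(e)$. Then $X$ has positive rank in $L/e$, so it lies in a block $G$ of $L/e$. If $G$ were the closure in $L/e$ of a thick set $Y\subseteq H$, then $X,Y,e$ would satisfy (1) in $L$, because $X\not\subseteq H$. This would contradict Lemma 2.3(i). By Lemma 2.2(i), there are thus at most $\delta$ possibilities for $G$. So for every $e\in F_i-H$, the star $\operatorname{St}_L(e)$ contains all but at most $\ell\delta$ members of $\mathcal Q_i$.

Suppose that $|\mathcal Q_i|>n\ell\delta+\ell$. We choose $p_0,\dots,p_n\in F_i-H$ in turn. Given $p_0,\dots,p_{j-1}$, some $X\in\mathcal Q_i$ lies in all their stars in $L$ and is not contained in $\operatorname{cl}_L(\{p_0,\dots,p_{j-1}\})$. As $X$ is thick and $X\not\subseteq H$, it has an element $p_j$ outside both this closure and $H$. The resulting set contradicts Lemma 2.3(ii). This proves (3).

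Finally, $N_m$ is a contraction of $M$ spanned by $S$, so $\mu(N_m)\le D^nc\,r(S)$. Summing (3) gives $\sum_i|\mathcal Q_i|\le n\ell D^nc\,r(S)+\ell m$. Together with (2), this proves the lemma. ∎

**Corollary 3.2.** *For all $d,n,c,k$ there is a $c'$ with the following property. If $M\in\mathcal R_n$ and $S_i$ is $c$-thin in $M/(S_1\cup\dots\cup S_{i-1})$ for $i=1,\dots,k$, then $S_1\cup\dots\cup S_k$ is $c'$-thin in $M$.*

*Proof.* The hypotheses persist in any contraction $N$ spanned by the union. By induction on $k$, the matroid $N/S_1$ is $c''$-sparse for a constant $c''$. Apply Lemma 3.1 to $N$ and $S_1$. ∎

## 4. The linear bound

A *petal* at a nonloop $u$ of $M$ is a set $G\subseteq E-\operatorname{cl}(u)$ that is thick in $M/u$ and spans $u$ in $M$.

**Lemma 4.1.** *Every petal $G$ at $u$ has an element $x$ such that $x\in\operatorname{St}_M(u)$ and $G\subseteq\operatorname{St}_{M/x}(u)$.*

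*Proof.* If $G\subseteq\operatorname{St}_M(u)$, then any $x\in G$ will do. Otherwise some cocircuit $C^*\ni u$ does not span $G$. Put $H=E-C^*$ and $Y=G\cap H$. As $\operatorname{cl}(C^*)$ is a flat of $M/u$, thickness gives $G\subseteq\operatorname{cl}(Y+u)$.

The set $Y$ is round in $M$. Indeed, suppose that $Y\subseteq F_1\cup F_2$ for flats $F_1,F_2\subseteq H$. Then $G$ is covered by the three flats $\operatorname{cl}(C^*)$, $\operatorname{cl}(F_1+u)$ and $\operatorname{cl}(F_2+u)$ of $M/u$. So $G\subseteq\operatorname{cl}(F_i+u)$ for some $i$, and $Y\subseteq\operatorname{cl}(F_i+u)\cap H=F_i$.

Since $G$ spans $u$, there is an $x\in G\cap C^*$. The pair $\{x\},Y$ satisfies (1) in $M$, so $x\in\operatorname{St}_M(u)$. The pair $Y,Y$ satisfies (1) in $M/x$. So the flat $\operatorname{St}_{M/x}(u)$ contains $Y+u$, and hence $G$. ∎

**Lemma 4.2.** *Let $M\in\mathcal R_n$, and let $G_1,\dots,G_m$ be petals at $u$ that are mutually skew in $M/u$. Put $S=\bigcup_iG_i+u$. There is a random basis $J$ of $(M/u)|S$ such that every set $Y$ not skew to $S$ in $M$ satisfies*
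$$\Pr[u\in\operatorname{cl}(Y\cup J)]\ge4^{-n}.$$

*Proof.* The matroid $(M/u)|G_i$ is loopless and round, hence connected. As $u$ is a nonloop spanned by $G_i$, the matroid $M|(G_i+u)$ is connected too. Take a basis of it containing $u$. This basis has at most $n+1$ elements, so at most $n$ fundamental circuits suffice to connect it. Hence $G_i+u$ has a connected spanning subset $W_i\ni u$ with $|W_i-u|\le2n$.

Independently for each $i$, let $J_i$ be a uniformly random basis of $(M/u)|W_i$. There are at most $4^n$ choices for $J_i$. Put $J=\bigcup_iJ_i$.

Given $Y$, we may assume that $u\notin\operatorname{cl}(Y)$. Let $i$ be least such that $Y$ is not skew to $W_1\cup\dots\cup W_i$, and condition on $J'=J_1\cup\dots\cup J_{i-1}$. The set $J'$ is skew to $Y$ and to $W_i$, while $Y$ is not skew to $J'\cup W_i$. It follows that $Y\cup J'$ is not skew to $W_i$.

Choose a maximal $Y_0\subseteq Y\cup J'$ that is skew to $W_i$, and let $y\in(Y\cup J')-Y_0$. In $M/Y_0$, the set $W_i$ is connected and spans the nonloop $y\neq u$. So $M/Y_0$ has a circuit $I\cup\{u,y\}$ with $I\subseteq W_i-\{u,y\}$. The set $I$ is independent in $M/u$, so $I\subseteq J_i$ with probability at least $4^{-n}$. In that event, $Y\cup J$ spans $u$. ∎

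**Theorem 4.3.** *For all $d\ge3$ and $n\ge0$ there is a $c$ such that $\beta(M)\le c\,r(M)$ for every $M\in\mathcal R_n$.*

*Proof.* We use induction on $n$. Matroids in $\mathcal R_0$ have rank zero and no blocks. Let $n\ge1$, suppose that all matroids in $\mathcal R_{n-1}$ are $c_0$-sparse, and let $M\in\mathcal R_n$. The constants $c_1,c_2$ below depend only on $d$ and $n$.

*The search.* We construct a random chain of flats $\operatorname{cl}(\varnothing)=U_0\subset U_1\subset\cdots$. For $t\ge1$ we also construct a set $C_t$ and an element $u_t\notin\operatorname{cl}(C_t)$ such that $U_t=\operatorname{cl}(C_t+u_t)$. While $U_t\ne E$, we take one of two steps.

- **Restart.** If $t=0$, or if $M/C_t$ has no petal at $u_t$, put $C_{t+1}=U_t$ and choose $u_{t+1}\in E-U_t$.
- **Growth.** Otherwise, choose a maximal family of petals at $u_t$ in $M/C_t$ that are mutually skew in $M/U_t$. Let $U_{t+1}$ be the span of $U_t$ and these petals. Draw $J$ as in Lemma 4.2, and put $C_{t+1}=C_t\cup J$ and $u_{t+1}=u_t$.

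Once $U_t=E$, put $U_s=E$ for all $s>t$. All choices other than $J$ follow a fixed rule, so $U_s$ is known before $C_s$ is drawn. Conditional on any history up to that point, every set $Y$ satisfies
$$r_{M/U_s}(Y)<r_{M/U_{s-1}}(Y)\quad\Longrightarrow\quad\Pr[u_s\in\operatorname{cl}(Y\cup C_s)]\ge4^{-n}.\tag{4}$$
For a restart, the probability is $1$. For a growth step, $Y$ is not skew to $U_s$ in $M/C_{s-1}$, and Lemma 4.2 applies.

*The layers are sparse.* Consider a growth step from $U_t$ to $U_{t+1}$. Let $S$ consist of one element from each chosen petal, as given by Lemma 4.1. Then $S$ is independent in $M/U_t$, so $u_t\notin\operatorname{cl}(C_t\cup S)$. Moreover,
$$S\subseteq\operatorname{St}_{M/C_t}(u_t)\qquad\text{and}\qquad U_{t+1}\subseteq\operatorname{St}_{M/(C_t\cup S)}(u_t).$$
By Lemma 2.3(iii), $S$ is $c_0$-thin in $M/U_t$, and $U_{t+1}$ is $c_0$-thin in $M/(U_t\cup S)$. By Corollary 3.2, $U_{t+1}$ is $c_1$-thin in $M/U_t$ for some $c_1\ge1$. This also holds for a restart, where $U_{t+1}$ has rank one in $M/U_t$.

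A second application of Corollary 3.2 shows that, for each $t\ge1$, the matroid
$$N_t=(M/U_{t-1})|U_{t+n}$$
is $c_2$-sparse.

*Blocks are reached soon after the search first affects them.* Let $X$ be a block of $M$. A *witness* for $X$ at time $t$ is a set $G\subseteq E-U_t$ that is thick in $M/U_t$, is not skew to $U_t$ in $M$, and satisfies $X\subseteq\operatorname{cl}_M(G)$. Let $T(X)$ be the first time $t$ at which $X\subseteq U_t$ or $X$ has a witness. Then $T(X)\ge1$, and the event $T(X)=t$ is decided before $C_t$ is drawn.

Call $X$ *good* if $X\subseteq U_{T(X)+n}$. We claim that $X$ is good with probability at least $4^{-n^2}$.

Condition on a history with $T(X)=t$, just before $C_t$ is drawn. We may assume that $X$ has a witness $G$ at time $t$. Put $g_s=r_{M/U_s}(G)$, so that $1\le g_t\le n$. If $g_t=g_{t-1}$, then $(M/U_t)|G=(M/U_{t-1})|G$, and $G$ would be a witness at time $t-1$. Hence $g_t<g_{t-1}$.

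Now suppose that $s\ge t$ and $0<g_s<g_{s-1}$. The set $G-U_s$ spans $G$ in $M/U_{s-1}$. This is trivial for $s=t$ and follows from thickness for $s>t$. By (4), with conditional probability at least $4^{-n}$, the set $G-U_s$ is a petal at $u_s$ in $M/C_s$. In that event the next step is a growth step. By maximality of the chosen family, $G-U_s$ is then not skew to $U_{s+1}$ in $M/U_s$, so $g_{s+1}<g_s$.

After at most $n$ consecutive successes the rank of $G$ is zero, and $X\subseteq\operatorname{cl}(G)\subseteq U_{t+n}$. This proves the claim.

*Counting.* Fix an outcome with at least $4^{-n^2}\beta(M)$ good blocks. Let $X$ be good, with $T(X)=t$. It is thick and has positive rank in $N_t$, so it lies in a block $Z$ of $N_t$.

The set $G=Z-U_{t-1}$ is thick in $M/U_{t-1}$. It contains $X-U_{t-1}$, so it spans $X$ in $M$. As it is not a witness at time $t-1$, it is skew to $U_{t-1}$, and therefore thick in $M$. Maximality of $X$ gives $X=\operatorname{cl}_M(G)$. So $t$ and $Z$ determine $X$. Consequently,
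$$4^{-n^2}\beta(M)\le\sum_{t\ge1}\beta(N_t)\le c_2\sum_{t\ge1}\big(r(U_{t+n})-r(U_{t-1})\big)\le c_2(n+1)\,r(M).$$
This completes the induction. ∎

*Proof of Theorem 1.2.* By Theorem B, $M\in\mathcal R_n$ for some $n=n(a,b,t)$. Apply Theorem 4.3 and Lemma 2.1(ii) with $d=\max\{3,\binom{b-1}{a}\}$. ∎

## 5. From a clique minor to local frame structure

From now on, fix $a$ and $b$, and let $d=\max\{3,\binom{b-1}{a}\}$.

Write $\lambda_M(A)=\sqcap_M(A,E-A)$. This function is submodular, and contracting one element lowers it by $0$ or $1$. A matroid is *vertically $(k+1)$-connected* if $\lambda_M(A)\ge k$ whenever neither $A$ nor $E-A$ is spanning.

Cliques are round. Indeed, two disjoint cocircuits would contain distinct basis elements $i$ and $j$, and both would then contain $e_{ij}$.

The important point in the next lemma is that the bound $3a$ does not depend on $k$.

**Lemma 5.1.** *For every $k$ there is a $t$ with the following property. Let $M\in\mathcal U(a,b)$ be vertically $(k+1)$-connected and have a rank-$t$ clique minor, and let $r(X)\le k$. Then $M$ has a contraction $M'$ with $M'|X=M|X$, and there is a set $Z$ with $r_{M'}(Z)\le3a$ such that $M'/Z$ has a spanning clique restriction.*

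*Proof.* Let $m=k+2a+2$. Choose $t>2k$ so that every $d^k$-colouring of the edges of $K_{t-k}$ has a monochromatic $K_m$. By enlarging $X$, we may assume that $r(X)=k$.

Let $N=M/C$ have a spanning clique restriction with basis $B$, where $|B|=t$. For $B'\subseteq B$, let $\langle B'\rangle$ consist of $B'$ and all $e_{ij}$ with $i,j\in B'$. Call a set *small* if it does not span $N$. Since $N$ is round, every small set $A$ satisfies $r_N(A)=\lambda_N(A)$.

*Step 1: we contract as much of $C$ as possible.* Choose a maximal $C_1\subseteq C$ such that $M_1=M/C_1$ satisfies
$$\lambda_{M_1}(A)\ge k\quad\text{for every small }A\supseteq X.\tag{5}$$
The empty set qualifies: either $E-A$ spans $M$, in which case $\lambda_M(A)=r(A)\ge k$, or vertical connectivity applies. Taking $A=X$ in (5) gives $\lambda_{M_1}(X)=r_{M_1}(X)=k$, so $M_1|X=M|X$.

Call a small set $A\supseteq X$ *tight* if $\lambda_{M_1}(A)=k$. Tight sets have rank at most $k$ in $N$. So the union of two tight sets is small, and it is tight by (5) and submodularity. Let $A_0$ be the largest tight set.

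We claim that $C\subseteq A_0$. Elements of $C_1$ are loops of $M_1$ and $N$, so they lie in $A_0$. For $e\in C-C_1$, maximality gives a small $A\supseteq X$ with $\lambda_{M_1/e}(A)<k$. We may assume that $e\in A$, since $e$ is a loop of $M_1/e$ and of $N$. Then $A$ is tight, so $e\in A_0$.

It follows that every $Y\subseteq E-A_0$ satisfies
$$r_{M_1}(Y)\le r_{M_1/A_0}(Y)+k\le r_N(Y)+k.\tag{6}$$

*Step 2: we reduce the excess rank from $k$ to $a$.* Let $B_1\subseteq B$ be a basis of $N/A_0$, so that $|B_1|\ge t-k$. In $N$, the set $\langle B_1\rangle$ is loopless and skew to $A_0$, so it is disjoint from $A_0$. By (6), it has rank at most $k$ in $M_1/B_1$. By Lemma 2.1, it is covered by at most $d^k$ sets of rank at most $a$ in $M_1/B_1$.

By the choice of $t$, there is a set $B_2\subseteq B_1$ of size $m$ such that $K=\langle B_2\rangle$ has rank at most $a$ in $M_1/B_1$. The set $B_1-B_2$ is independent in $N/K$, and hence in $M_1/K$. Therefore
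$$r_{M_1}(K)=r_{M_1}(K\cup B_1)-|B_1-B_2|\le m+a.$$

*Step 3: we make $K$ spanning.* Every $A$ with $X\subseteq A\subseteq E-K$ has $\lambda_{M_1}(A)\ge k$. For small $A$ this is (5). Otherwise $\lambda_{M_1}(A)\ge\lambda_N(A)=r_N(E-A)\ge m$.

Applying this to $A=(Y\cup X)-K$, we obtain, for every $Y\subseteq E$,
$$r_{M_1/X}(Y)+r_{M_1/K}(E-Y)\ge r(M_1)+k-r_{M_1}(X)-r_{M_1}(K)=r(M_1/K).$$
By the matroid intersection theorem, some basis $J$ of $M_1/K$ is independent in $M_1/X$. Put $M'=M_1/J$. Then $M'|X=M|X$, $M'|K=M_1|K$, and $K$ spans $M'$.

Extend $B_2$ to a basis of $M'$ using at most $a$ elements $e_{ij}\in K$. Let $B_3$ be the set of their indices, so that $|B_3|\le2a$. Put $Z=\langle B_3\rangle$ and $B_4=B_2-B_3$.

The set $B_4$ spans $M'/Z$, so $K$ has rank at most $|B_4|$ in $M_1/Z$. It has rank exactly $|B_4|$ in the further contraction $N/Z$. Hence
$$(M'/Z)|K=(M_1/Z)|K=(N/Z)|K.$$
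So $\langle B_4\rangle$ is a spanning clique of $M'/Z$, and $r_{M'}(Z)=r(M')-|B_4|\le3a$. ∎

A matroid is *$\rho$-locally frame* if all its restrictions of rank at most $\rho$ are frame matroids.

**Lemma 5.2.** *For all $n$ and $\rho$ there are $k$ and $t$ with the following property. Let $M\in\mathcal U(a,b)$ be vertically $(k+1)$-connected, with a rank-$t$ clique minor and no rank-$n$ projective geometry minor. Then $M/W$ is $\rho$-locally frame for some $W$ with $r(W)\le k$.*

*Proof.* Take $k_0$ from Theorem C, and put $s=k_0+3a$ and $k=(s+1)\rho$. Take $t$ from Lemma 5.1.

If the conclusion fails, we can greedily choose $\varnothing=W_0\subset W_1\subset\dots\subset W_{s+1}$ so that each *layer* $(M/W_{i-1})|W_i$ has rank at most $\rho$ and is not a frame matroid.

Apply Lemma 5.1 with $X=W_{s+1}$. The matroid $M'$ has the same layers as $M$. It is within distance $3a$ of $M'/Z$, since contracting an element amounts to adding and contracting a parallel copy. By Theorem C, $M'$ is within distance $s$ of a frame matroid.

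Consider two adjacent matroids, arising from an extension by an element $e$. They have the same $i$th layer unless $e\in\operatorname{cl}(W_i)-\operatorname{cl}(W_{i-1})$ in the extension. This happens for at most one $i$. Hence one of the $s+1$ layers of $M'$ is a minor of a frame matroid, a contradiction. ∎

## 6. Counting in locally frame matroids

Consider a frame matroid, with $V$ as in the definition. The *support* $\sigma(X)$ is the smallest subset of $V$ that spans $X$. We use the following facts.

- We have $r(X)\le|\sigma(X)|$, and sets with disjoint supports are skew.
- If $X\subseteq\operatorname{cl}(Y)$, then $\sigma(X)\subseteq\sigma(Y)$.
- Every triangle has an element whose support has size two.
- If $X$ is thick, then $|\sigma(X)|\le2$.

For the last fact, suppose that $v_1,v_2,v_3\in\sigma(X)$ are distinct. The three flats $\{e:v_i\notin\sigma(e)\}$ cover $X$, and none contains it.

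**Lemma 6.1.** *Let $M$ be a $15000$-locally frame matroid of positive rank. Let $\mathcal B$ be a family of thick sets of rank $1$ or $2$ such that every flat of rank at most $4$ contains at most $\ell$ members of $\mathcal B$. A* link *at a nonloop $u$ is a pair $(X,Y)\in\mathcal B^2$ that satisfies (1) and has $X\not\subseteq\operatorname{cl}(u)$.*

*If every nonloop has $\Delta$ links with distinct first members, then $\Delta\le2\ell\sqrt{|\mathcal B|}$.*

*Proof.* Suppose not. In particular, $\Delta>2\ell$. For each nonloop $x$, fix a set $\Lambda(x)$ of $\Delta$ links at $x$ with distinct first members. A link at $x$ has total rank at most $3$ and spans $x$. Each $F\in\mathcal B$ occurs in at most $\ell$ links of $\Lambda(x)$, because their first members all lie in $\operatorname{cl}(F+x)$.

For $X\in\mathcal B$, let $P_X\subseteq X$ consist of a single nonloop if $r(X)=1$, and of a triangle if $r(X)=2$. Write $X\to F$ if $r(X\cup F)\le3$ and $F$ occurs in a link of $\Lambda(x)$ for some $x\in P_X$. We say that this link *certifies* $X\to F$.

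The following two statements hold for the supports in any frame restriction containing the sets involved.

**(a)** *If $\sigma(x)=\{1,2\}$ and $(X,Y)$ is a link at $x$ with $\sigma(X)\not\subseteq\{1,2\}$, then the supports of $X$ and $Y$ are $\{1,j\}$ and $\{2,j\}$, in some order, for some $j\notin\{1,2\}$.*

Indeed, take $j\in\sigma(X)-\{1,2\}$. By (1), $j\in\sigma(Y)$ and $\{1,2\}\subseteq\sigma(X)\cup\sigma(Y)$.

**(b)** *If a link $(X',Y')$ at $x\in P_X$ certifies $X\to F$, then $\sigma(X)$ and $\sigma(F)$ are not disjoint sets of size two.*

Suppose they are. If $F=X'$, then (1) gives $\sigma(Y')=\sigma(F)$, and then $\sigma(x)\subseteq\sigma(F)$, which is impossible. So $F=Y'$, and (1) gives $\sigma(x)\subseteq\sigma(X')$.

Take $z\in X'-\operatorname{cl}(x)$. Since $z\in\operatorname{cl}(F+x)$, the set $\{x,z\}$ is not skew to $F$. So $\sigma(X')$ meets $\sigma(F)$, which forces $|\sigma(x)|=1$. Hence $r(X)=2$. As $X$ and $F$ are skew and $r(X\cup F)\le3$, we get $r(F)=1$. But then $F\subseteq\operatorname{cl}(\{x,z\})$, so $\sigma(X')$ contains the three elements of $\sigma(x)\cup\sigma(F)$. This contradiction proves (b).

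*Counting paths.* Fix a nonloop $u$, and let $\mathcal A_u$ be the set of first members of the links in $\Lambda(u)$. Call $F\in\mathcal B$ *popular* if $X\to F$ for more than $\ell$ sets $X\in\mathcal A_u$. Call $X\in\mathcal A_u$ *typical* if $X\to F$ for at most $\Delta/(2\ell)$ unpopular sets $F$.

There are at most $\ell|\mathcal B|$ pairs $X\to F$ with $X\in\mathcal A_u$ and $F$ unpopular. So at most $2\ell^2|\mathcal B|/\Delta<\Delta/2$ members of $\mathcal A_u$ are not typical, and more than $\ell$ are typical.

For a typical $X$ and $x\in P_X$, call a link in $\Lambda(x)$ *clean* if each of its members $F$ with $X\to F$ is popular. At most $\Delta/2$ links in $\Lambda(x)$ are not clean, so more than $\ell$ are clean.

*A bounded configuration.* Call a subfamily of $\mathcal B$ *wide* if it has at most five members and their union has rank at least $5$. Every subfamily with more than $\ell$ members contains a wide one.

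The matroid $M$ has a triangle $T$. To see this, take any link $(X,Y)$ at an element $u$. Either $X$ or $Y$ has rank $2$, or $u$, $X$ and $Y$ are three distinct collinear points.

For each $u\in T$, select links as follows, with all terms taken relative to $u$.

1. Choose a wide family of typical sets $X$, and select their links in $\Lambda(u)$.
2. For each such $X$ and each $x\in P_X$, select clean links in $\Lambda(x)$ whose first members form a wide family.
3. For each popular member $F$ of a link selected in step 2, choose a wide family of sets $X^*\in\mathcal A_u$ with $X^*\to F$. For each $X^*$, select its link in $\Lambda(u)$ and a link certifying $X^*\to F$.

We have selected at most $15+225+4500=4740$ links. Their span has rank at most $14220$, so it is a frame restriction. Fix supports for it. In a wide family, the supports cannot all lie in one set of size at most four.

Some $u\in T$ has support of size two, say $\{1,2\}$. By step 1 and (a), some chosen typical set $X$ has support $\{1,3\}$, after relabelling. Some $x\in P_X$ has the same support.

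By step 2 and (a), some selected clean link at $x$ has members with supports $\{1,4\}$ and $\{3,4\}$, where $4$ denotes an element of $V$ outside $\{1,2,3\}$. Let $F$ be the member with support $\{3,4\}$. Then $r(X\cup F)\le3$, so $X\to F$, and $F$ is popular.

By step 3, some chosen $X^*$ with $X^*\to F$ has $\sigma(X^*)\not\subseteq\{1,2,3,4\}$. By (a), its support is $\{1,5\}$ or $\{2,5\}$ for a further element $5$ of $V$. This is disjoint from $\sigma(F)$, contradicting (b). ∎

## 7. The quadratic bound and the conjecture

Every graphic matroid is a minor of some $M(K_s)$, and every bicircular matroid is a minor of some $B(K_s)$. Both classes contain cliques of every rank $t$: take $M(K_{t+1})$, and the bicircular matroid of $K_t$ with a loop added at each vertex.

*Proof of Theorem 1.3.* Let $\mathcal C$ be the class of matroids in $\mathcal U(a,b)$ with no rank-$n$ projective geometry minor. Use $\mu$ with $h=a$. Take $k$ and $t$ from Lemma 5.2 with $\rho=\max\{a,15000\}$, enlarging $t$ so that $t>k^2$. Put $\ell=d^{k+4}$.

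Let $\gamma$ be sufficiently large in terms of these constants. We show that $\mu(M)\le\gamma\,r(M)^2$ for all $M\in\mathcal C$. This suffices, since $\tau_a\le\beta\le\mu$. Suppose that $M$ is a counterexample of least rank $r$.

*$M$ has a rank-$t$ clique minor.* We have $\beta(M)>\gamma D^{-a}r$. For large $\gamma$, Theorem 4.3 gives a round minor of rank as large as we wish. Theorem B and the remark above then give the clique. In particular, $r>k^2$.

*$M$ is vertically $(k+1)$-connected.* Otherwise $E$ is the union of two flats of ranks $r_1,r_2\le r-1$ with $r_1+r_2\le r+k-1$. Every block of $M$ is a block of the restriction to one of these flats. By minimality,
$$\mu(M)\le\gamma(r_1^2+r_2^2)\le\gamma\big((r-1)^2+k^2\big)\le\gamma r^2,$$
a contradiction.

*$M$ has few blocks, and each nonloop has many neighbours.* Let $u$ be a nonloop. By minimality, $\mu(M/u)\le\gamma(r-1)^2$. By Lemma 2.2(ii), $u$ has at least $\gamma D^{-a}r$ neighbours. Every block of $M$ lies in a block of $M/u$, which has rank at most $a+1$ in $M$. So Lemma 2.1(i) gives
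$$\beta(M)\le d^{a+1}\beta(M/u)\le d^{a+1}\gamma r^2.$$

By Lemma 5.2, there is a set $W$ with $r(W)\le k<r$ such that $M/W$ is $\rho$-locally frame. Let $\mathcal B$ consist of the blocks of $M$ that have positive rank in $M/W$. They are thick in $M/W$ and have rank at most $a\le\rho$, so they have rank $1$ or $2$ there. A flat of rank at most $4$ in $M/W$ contains at most $\ell$ blocks of $M$.

Condition (1) is preserved by contraction. So, for each nonloop $u$ of $M/W$, every neighbour of $u$ in $M$ that is not contained in $\operatorname{cl}_{M/W}(u)$ is the first member of a link at $u$. At most $\ell$ neighbours are excluded. Lemma 6.1, applied to $M/W$, now gives
$$\gamma D^{-a}r-\ell\le2\ell\,r\sqrt{d^{a+1}\gamma}.$$
Hence $\gamma D^{-a}\le\ell+2\ell\sqrt{d^{a+1}\gamma}$, which is false for large $\gamma$. ∎

*Proof of Theorem 1.1.* Suppose that outcomes 3 and 4 fail. Then $\mathcal M\subseteq\mathcal U(a,b)$ for some $b$, and by Theorem A, $\tau_a$ is polynomially bounded on $\mathcal M$.

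For $n\ge a$ and every prime power $q$, we have $\tau_a(\mathrm{PG}(n-1,q))\ge2^{n-a}$. So, for some $n$, the class $\mathcal M$ contains no rank-$n$ projective geometry. Theorem 1.3 gives a quadratic bound on $\mathcal M$.

If $\mathcal M$ contains all graphic matroids or all bicircular matroids, then outcome 2 holds. Otherwise $\mathcal M$ omits both $M(K_t)$ and $B(K_t)$ for some $t$, and Theorem 1.2 gives outcome 1. ∎
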